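# Isometric immersions of the $n$-sphere into the $2n$-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the unit sphere $S^n$ admits smooth isometric immersions into arbitrarily small balls of the unit sphere $S^{2n}$. Hence Ferus' theorem, by which every isometric immersion $S^n\to S^{2n-1}$ is totally geodesic, is sharp in every dimension. The construction rests on a quadratic relation like that between a Guichard net and its associated and dual systems, and on a linear family of Combescure transforms that lets a rounded fold turn from one normal direction into another.

## 1. Introduction

Isometric immersions between spheres of equal radius are rigid in low codimension. Building on the work of Chern and Kuiper [2], O'Neill and Stiel [7] showed that an isometric immersion $S^n\to S^{n+p}$ of unit spheres is totally geodesic if $2p\le n$. Ferus [4] extended this to all $p\le n-1$. For $p=n+1$ the conclusion fails, since the Clifford torus gives an isometric immersion $\mathbb R^{n+1}\to S^{2n+1}$, which can be restricted to $S^n$ (see [1, 3] for background).

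This leaves the codimension $p=n$. Ferus and Pinkall [5] constructed isometric immersions $S^2\to S^4$ that are not totally geodesic. For $n\ge 3$ it has, to our knowledge, remained open whether such immersions $S^n\to S^{2n}$ exist.

In this paper we settle the problem in a strong form: *for every $n\ge2$, the sphere $S^n$ admits smooth isometric immersions into arbitrarily small balls of $S^{2n}$* (Theorem 4.3).

The construction has a formal parallel in Szewieczek's duality for Guichard nets [8]. A Guichard net $f$ has distinguished Combescure transforms $\hat f$ and $f^\star$, its associated and dual systems. The formulas of [8] amount to
$$(d\hat f,d\hat f)+(df,df^\star)=g,$$
where $g$ is a fixed flat metric. The dual is obtained by a quadrature, and the relation persists along the family $\hat f_c=\hat f+cf$, $f^\star_c=f^\star-2c\hat f-c^2f$. In any relation of this form, $\hat f_c$ induces the metric $g$ as soon as the dual $f_c^\star$ degenerates to a point.

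We apply this to the map $(s_0,\dots,s_n)\mapsto(|s_0|,\dots,|s_n|)$, which folds $S^n$ onto a simplex. Rounding off its $n+1$ folds costs $n+1$ normal directions, one too many. However, at most $n$ folds meet at any point. So the folds can share $n$ directions, provided that a fold can change its normal direction along its length.

In Section 3 we construct such twisted folds. They are governed by a nonlinear system, which becomes a linear equation on a family of Combescure related curves. This equation has positive solutions for any amount of twist.

In Section 4 we combine $n+1$ twisted folds and let the dual degenerate. This already gives immersions $S^n\to S^{2n}$ that are not totally geodesic. We then make the image small without using further dimensions.

Besides Combescure transforms, as in [8], we use two classical devices: the lift to the light cone from Möbius geometry, and the parametrization of a curve by its tangent direction, as in the Weierstrass formula for null curves. We do not obtain embeddings or real analytic immersions.

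## 2. Preliminaries

Smooth means $C^\infty$. We write $(\cdot,\cdot)$ for the Euclidean inner product, and products of 1-forms are symmetric. A map $F$ on a cone is *homogeneous* if $F(ts)=tF(s)$ for all $t>0$.

### 2.1. Spheres and cones

Let $F:\mathbb R^{n+1}\setminus\{0\}\to\mathbb R^{N+1}$ be a homogeneous isometric immersion. Then $|F(s)|=|dF_s(s)|=|s|$, so $F$ restricts to an isometric immersion $S^n\to S^N$. We may therefore work with cones throughout.

To save dimensions we use the following observation. If two smooth functions $\alpha$ and $\beta$ have disjoint supports, then
$$d(\alpha+\beta)^2=d\alpha^2+d\beta^2. \tag{1}$$

### 2.2. Associated and dual maps

Let $V\subset W$ be Euclidean vector spaces with orthogonal projection $\pi:W\to V$, and let $g$ be a symmetric 2-tensor on a manifold $M$.

**Definition 2.1.** A map $f^\star:M\to V$ is *dual* to $f:M\to V$, with respect to $g$ and the *associated map* $\hat f:M\to W$, if
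$$(d\hat f,d\hat f)+(df,df^\star)=g. \tag{2}$$

As in [8, §3.1], associated and dual maps come in 1-parameter families:

**Lemma 2.2.** *If (2) holds, then for each $c\in\mathbb R$ it also holds for $f$ and*
$$\hat f_c:=\hat f+cf,\qquad f_c^\star:=f^\star-2c\,\pi\hat f-c^2f .$$
*In particular, $\hat f_c$ induces $g$ on any submanifold on which $f_c^\star$ vanishes.*

*Proof.* The first term of (2) increases by $2c(df,d\pi\hat f)+c^2(df,df)$, and the second decreases by the same amount. ∎

The next lemma produces homogeneous solutions of (2).

**Lemma 2.3.** *Suppose that $\gamma(x,s)\in\mathbb R^3$ and $x^\star(x,s)\in\mathbb R$ satisfy*
$$(d\gamma,d\gamma)+dx\,dx^\star=ds^2. \tag{3}$$
*Put $y:=s^2-|\gamma|^2-xx^\star$ and define, for $w>0$,*
$$(\Gamma,w^\star,\xi^\star)(w,\xi,s):=w\cdot(\gamma,y,x^\star)\Big(\frac{\xi}{w},\frac sw\Big).$$
*Then*
$$(d\Gamma,d\Gamma)+dw\,dw^\star+d\xi\,d\xi^\star=ds^2. \tag{4}$$

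*Proof.* Consider the quadratic form $B=|\Gamma|^2+ww^\star+\xi\xi^\star-s^2$ on $\mathbb R^8$. The map $Z=(\gamma,1,y,x,x^\star,s)$ satisfies $B(Z,Z)=0$, hence $B(Z,dZ)=0$. By (3) it also satisfies $B(dZ,dZ)=0$. Therefore $B(d(wZ),d(wZ))=0$, which is (4). ∎

## 3. Twisted folds

### 3.1. Folds

In this section $I:=[-2,2]$, the function $\theta:I\to\mathbb R$ is smooth, and $q:=(\theta')^2$. We study smooth families of plane curves whose planes rotate about a common axis:
$$\gamma(x,s)=\big(\sigma(x,s),\ r(x,s)\cos\theta(x),\ r(x,s)\sin\theta(x)\big),\qquad (x,s)\in I\times\mathbb R. \tag{5}$$

**Definition 3.1.** The family (5) is a *fold with twist $\theta$* if there are a smooth function $x^\star$ satisfying (3) and a constant $L>0$ such that
$$(\sigma,r,x^\star)=(|s|,0,0)\qquad\text{for } |s|\ge L .$$

The existence of the dual $x^\star$ is a condition on $\gamma$ alone:

**Proposition 3.2.** *A function $x^\star$ satisfying (3) exists if and only if*
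$$\sigma_s^2+r_s^2=1\qquad\text{and}\qquad \sigma_s\sigma_{xx}+r_s(r_{xx}-qr)=0. \tag{6}$$
*In this case it is obtained by integrating*
$$dx^\star=-|\gamma_x|^2dx-2(\gamma_x,\gamma_s)\,ds. \tag{7}$$

*Proof.* Comparing coefficients shows that (3) is equivalent to $|\gamma_s|=1$ together with (7). The right-hand side of (7) is closed if and only if $(\gamma_{xx},\gamma_s)=0$. By (5), this is the second equation of (6). ∎

A rigid rotation of a fixed curve violates (6) wherever $q\,r\,r_s\neq0$, so the curve has to deform while its plane turns. The aim of this section is to show that this is always possible.

**Theorem 3.3.** *For every smooth $\theta:I\to\mathbb R$ there exists a fold with twist $\theta$.*

To prove this we prescribe the unit tangent $(\sigma_s,r_s)=(\tanh\tau,\,1/\cosh\tau)$ as a function of a new parameter $\tau\in\mathbb R$. All curves with these tangents are Combescure transforms of each other. Up to translation they are determined by their Lamé coefficient $\partial s/\partial\tau=K\cosh\tau$. We shall see that (6) then follows from the linear equation
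$$\mathcal LK:=K_{xx}+q\,(K_{\tau\tau}-K)=0. \tag{8}$$

### 3.2. Positive solutions of the linear equation

Fix $0<\delta\le1$ such that $25\delta q\le2$ on $I$, and let
$$\phi(\tau):=\frac1{(1+\delta^2\tau^2)\cosh\tau}.$$
All derivatives of $\log\phi$ of positive order are bounded. Moreover, $|(\log\phi)'|\le1+\delta$ and $(\log\phi)''\le2\delta^2$. Hence
$$|\phi^{(k)}|\le C_k\phi\quad(k\ge0),\qquad \phi''\le(1+5\delta)\phi. \tag{9}$$

**Lemma 3.4.** *Equation (8) has a smooth solution $K$ on $I\times\mathbb R$ that is even in $\tau$ and satisfies*
$$K(\pm2,\tau)=\phi(\tau),\qquad K\ge c_0\phi,\qquad |\partial_x^j\partial_\tau^kK|\le C_{jk}\phi\quad(j,k\ge 0), \tag{10}$$
*with positive constants $c_0$ and $C_{jk}$.*

*Proof.* For $\lambda\in\mathbb R$ let $y_\lambda$ be the solution of
$$y''=(1+\lambda^2)\,q\,y,\qquad y(\pm2)=1 .$$
Since $q\ge0$, this solution exists, is unique, depends continuously on $\lambda$, and satisfies $0\le y_\lambda\le1$. By Rolle's theorem $y_\lambda'$ has a zero. The equation therefore bounds each $x$-derivative of $y_\lambda$ by a polynomial in $\lambda$.

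Since $\phi$ is an even Schwartz function, so is its Fourier transform $\mathcal F\phi$. Thus
$$K(x,\tau):=\frac1{2\pi}\int_{\mathbb R}\mathcal F\phi(\lambda)\,y_\lambda(x)\,e^{i\lambda\tau}d\lambda$$
is a smooth real solution of (8), even in $\tau$, with $K(\pm2,\cdot)=\phi$. For fixed $k$, the functions $\lambda\mapsto\lambda^k\mathcal F\phi(\lambda)y_\lambda(x)$, $x\in I$, form a compact subset of $L^1(\mathbb R)$. By the Riemann–Lebesgue lemma, $\partial_\tau^kK\to0$ as $|\tau|\to\infty$, uniformly in $x$.

We use the following minimum principle: *if $\mathcal Lu\le0$, if $u\ge0$ for $x=\pm2$, and if $u\to0$ uniformly as $|\tau|\to\infty$, then $u\ge0$.* Indeed, for $\eta>0$ the function $u_\eta=u+\eta(5-x^2)$ is positive for $x=\pm2$ and for large $|\tau|$, and $\mathcal Lu_\eta<0$. At a negative interior minimum we would have $\mathcal Lu_\eta\ge0$. Hence $u_\eta\ge0$, and we let $\eta\to0$.

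By (9) and the choice of $\delta$,
$$\mathcal L\big((5-x^2)\phi\big)\le(-2+25\delta q)\phi\le0 .$$
The derivatives $\partial_\tau^kK$ also solve (8). Applying the minimum principle to $K$, to $(5-x^2)\phi-K$ and to $C_kK\pm\partial_\tau^kK$ gives
$$0\le K\le5\phi,\qquad|\partial_\tau^kK|\le C_kK .$$

In particular, (8) yields $K_{xx}\le\mu^2K$ for a constant $\mu>0$. For fixed $\tau$, comparison with the solution of $y''=\mu^2y$ with the same boundary values shows that
$$K(x,\tau)\ge\frac{\cosh\mu x}{\cosh2\mu}\,\phi(\tau).$$

Finally, let $u=\partial_\tau^kK$. By (8) we have $|u_{xx}|\le C\phi$. Since $u(-2,\tau)=u(2,\tau)$, it follows that $|u_x|\le4C\phi$. The bounds for higher $x$-derivatives follow inductively by differentiating (8). ∎

### 3.3. Construction of the folds

The solution $K$ gives a family of half turns:

**Lemma 3.5.** *There are a constant $\ell>0$, a function $\rho:I\to\mathbb R$ with $\rho''=q\rho$, and a smooth solution $(\sigma_0,r_0)$ of (6) on $I\times\mathbb R$ such that*
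$$(\sigma_0,r_0)=(-s,0)\ \text{ for } s\le0,\qquad(\sigma_0,r_0)=(s-\ell,\rho(x))\ \text{ for } s\ge\ell, \tag{11}$$
$$\sigma_0(x,\ell-s)=\sigma_0(x,s),\qquad r_0(x,\ell-s)=\rho(x)-r_0(x,s). \tag{12}$$

*Proof.* Define
$$(\tilde s,\tilde\sigma,\tilde r)(x,\tau):=\int_{-\infty}^\tau K(x,t)\,(\cosh t,\ \sinh t,\ 1)\,dt .$$
By (10) we may differentiate under the integral. Moreover, $e^{|t|}K$ and $e^{|t|}K_t$ tend to zero as $|t|\to\infty$, so the integrations by parts below have no boundary terms at infinity.

Let $\ell:=\int_{\mathbb R}K\cosh t\,dt$ and $\rho:=\int_{\mathbb R}K\,dt$. Equation (8) and integration by parts give $\ell''=0$ and $\rho''=q\rho$. Since $\ell(-2)=\ell(2)$, the function $\ell$ is constant. Since $K$ is even,
$$(\tilde s,\tilde\sigma,\tilde r)(x,-\tau)=(\ell-\tilde s,\ \tilde\sigma,\ \rho-\tilde r)(x,\tau). \tag{13}$$
As $K>0$, the map $(x,\tau)\mapsto(x,\tilde s)$ is a diffeomorphism onto $I\times(0,\ell)$. On this strip we define $\sigma_0$ and $r_0$ by
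$$\sigma_0(x,\tilde s)=\tilde\sigma,\qquad r_0(x,\tilde s)=\tilde r, \tag{14}$$
and outside it by (11). Then (12) follows from (13).

*The equations.* We omit the index $0$. Outside the strip, (6) is clear. Inside it we have $\sigma_s=\tanh\tau$ and $r_s=1/\cosh\tau$, which gives the first equation of (6).

Differentiate the two identities (14) twice with respect to $x$ at fixed $\tau$, multiply them by $\sigma_s$ and $r_s$ respectively, and add. Since $\sigma_s\sigma_{xs}+r_sr_{xs}=\sigma_s\sigma_{ss}+r_sr_{ss}=0$, we obtain
$$\sigma_s\sigma_{xx}+r_sr_{xx}=\sigma_s\tilde\sigma_{xx}+r_s\tilde r_{xx}-\tilde s_{xx}
=\frac1{\cosh\tau}\int_{-\infty}^\tau K_{xx}(x,t)\,G(t)\,dt,$$
where $G(t):=1-\cosh(\tau-t)$. This function satisfies $G(\tau)=G'(\tau)=0$ and $G-G''=1$. By (8), the integral therefore equals
$$q\int_{-\infty}^\tau(K-K_{tt})\,G\,dt=q\int_{-\infty}^\tau K\,dt=q\,\tilde r .$$
This is the second equation of (6).

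*Smoothness.* By (12) it suffices to consider $s\searrow0$. By (10), this is equivalent to $\tau\to-\infty$, uniformly in $x$. The functions
$$\tilde\sigma+\tilde s=\int_{-\infty}^\tau Ke^t\,dt\qquad\text{and}\qquad\tilde r=\int_{-\infty}^\tau K\,dt$$
are $O(e^\tau)$, together with all their derivatives in $(x,\tau)$.

The coordinate vector fields of the chart $(x,s)$ are
$$\partial_x-\frac{\tilde s_x}{\tilde s_\tau}\,\partial_\tau\qquad\text{and}\qquad\frac1{\tilde s_\tau}\,\partial_\tau .$$
All derivatives of $\tilde s$ are bounded, and $\tilde s_\tau\ge c_0/(1+\delta^2\tau^2)$. So the coefficients of these vector fields, and all their derivatives, grow at most polynomially in $\tau$. Consequently, each derivative of $\sigma_0+s$ and of $r_0$ in the chart $(x,s)$ is $O(|\tau|^Ne^\tau)$ for some $N$, and thus tends to zero uniformly as $s\searrow0$. Hence the extension (11) is smooth. ∎

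A half turn ends at the height $\rho(x)$ above the axis. To return to the axis we join three Combescure related half turns, with factors $1$, $-2$ and $1$.

*Proof of Theorem 3.3.* Suppressing the variable $x$, we define
$$(\sigma,r)(s):=\begin{cases}
\big(2\ell+\sigma_0(s+2\ell),\ \ r_0(s+2\ell)\big), & s\le-\ell,\\[3pt]
\big(2\ell-2\sigma_0(\tfrac{s+\ell}2),\ \ \rho-2r_0(\tfrac{s+\ell}2)\big), & |s|\le\ell,\\[3pt]
\big(2\ell+\sigma_0(s-\ell),\ \ r_0(s-\ell)-\rho\big), & s\ge\ell .
\end{cases}$$
Each piece solves (6), because $\rho''=q\rho$. By (11), the two pieces that meet at $s=-\ell$ agree there to infinite order with $(3\ell+s,\rho)$. The two that meet at $s=\ell$ agree there to infinite order with $(3\ell-s,-\rho)$. Thus $(\sigma,r)$ is a smooth solution of (6), and it equals $(|s|,0)$ for $|s|\ge2\ell$.

Let $x^\star$ be given by (7). It is constant on each of the regions $s\le-2\ell$ and $s\ge2\ell$. By (12), $\sigma$ is even and $r$ is odd in $s$. Hence $(\gamma_x,\gamma_s)=\sigma_x\sigma_s+r_xr_s$ is odd, and $x^\star$ is even. So the two constants coincide, and we may take them to be zero. ∎

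## 4. Spheres in codimension $n$

Let $n\ge2$. For $s=(s_0,\dots,s_n)\in\mathbb R^{n+1}$ we write $\bar s:=(|s_0|,\dots,|s_n|)$, and we let $\Delta:=\{\bar s: s\in S^n\}$. Where $v_0+\dots+v_n>0$, we put
$$x_m(v):=\frac{v_0+\dots+v_{m-1}}{v_0+\dots+v_n},\qquad 0\le m\le n+1,$$
so that $x_0=0$ and $x_{n+1}=1$. Given numbers
$$0<a_0<b_0<a_1<b_1<\dots<a_n<b_n<a_{n+1}:=1, \tag{15}$$
we define compact subsets of the simplex $\Delta$ by
$$D_m:=\{v\in\Delta: x_m(v)\le b_{m-1}\}\ \cup\ \{v\in\Delta: v_m=0,\ x_m(v)\ge a_m\},\qquad1\le m\le n.$$

### 4.1. Folding the sphere onto a simplex

We first round off the map $s\mapsto\bar s$, using the $m$-th normal direction only near $D_m$.

**Proposition 4.1.** *For all numbers (15) and every $\eta>0$ there is a homogeneous isometric immersion*
$$(P,z_1,\dots,z_n):\mathbb R^{n+1}\setminus\{0\}\to\mathbb R^{n+1}\times\mathbb R^n$$
*such that, for $s\in S^n$,*

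(i) *$|(P,z)(s)-(\bar s,0)|<\eta$;*

(ii) *$\operatorname{dist}(P(s),D_m)<\eta$ whenever $s\in\operatorname{supp}z_m$.*

*Proof.* For $0\le i\le n$ choose a smooth function $\theta_i$ on $I$ with $\theta_i=0$ for $x\le a_i$ and $\theta_i=\pi/2$ for $x\ge b_i$. Apply Lemma 2.3 to a fold with twist $\theta_i$. This gives smooth homogeneous functions $\Sigma_i,R_i,w_i^\star,\xi_i^\star$ of $(w,\xi,s_i)$, defined for $|\xi|<2w$, that satisfy (4) with
$$\Gamma_i=(\Sigma_i,\alpha_i,\beta_i),\qquad\alpha_i:=R_i\cos\theta_i(\xi/w),\qquad\beta_i:=R_i\sin\theta_i(\xi/w).$$
There are constants $L$ and $C$ such that

(a) the functions $\Sigma_i-|s_i|$, $R_i$, $w_i^\star$, $\xi_i^\star$ vanish for $|s_i|\ge Lw$ and are bounded in absolute value by $Cw$;

(b) their first derivatives with respect to $w$ and $\xi$ are bounded in absolute value by $C$.

Indeed, each of them has the form $w\,u(\xi/w,s_i/w)$, where $u$ vanishes outside $I\times[-L,L]$. The derivatives in (b) are $u-xu_x-su_s$ and $u_x$, to which the term $|s_i|$ does not contribute.

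*The dual pair.* Let $U$ be the open cone of all pairs $(v,s)$ in $\mathbb R^{n+1}\times\mathbb R^{n+1}$ with $\|v-\bar s\|_1<|s|/3$. Since $|s|\le\|s\|_1$, we have $\sum_jv_j>\frac23\|s\|_1$ and $|x_i(v)|<2$ on $U$. For $\varepsilon>0$ we evaluate the functions with index $i$ at $(w,\xi_i,s_i)$, where
$$w:=\varepsilon(v_0+\dots+v_n),\qquad\xi_i:=\varepsilon(v_0+\dots+v_{i-1}).$$
They thereby become homogeneous functions on $U$, and $\xi_i/w=x_i(v)$. Put $\Sigma:=(\Sigma_0,\dots,\Sigma_n)$ and define $v^\star=(v_0^\star,\dots,v_n^\star)$ by
$$v_j^\star:=\varepsilon\sum_{i=0}^nw_i^\star+\varepsilon\sum_{i>j}\xi_i^\star .$$
Summing the relations (4) gives
$$(d\Sigma,d\Sigma)+\sum_{i=0}^n(d\alpha_i^2+d\beta_i^2)+(dv,dv^\star)=(ds,ds).$$
Thus $v^\star$ is dual to $v$ with respect to the associated map $(\Sigma,\alpha,\beta)$.

*Degenerating the dual.* We use Lemma 2.2 with $c=-2$. The new dual $v^\star+4\Sigma-4v$ vanishes exactly where
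$$v=T(v,s):=\Sigma+\tfrac14v^\star. \tag{16}$$
By (a) and (b), we have $T-\bar s=O(\varepsilon)$ and $\partial_vT=O(\varepsilon)$, uniformly for $s\in S^n$ and $\|v-\bar s\|_1\le\frac14$. For small $\varepsilon$, the map $T(\cdot,s)$ is therefore a contraction of this closed ball into its interior. Its unique fixed point satisfies $v(s)=\bar s+O(\varepsilon)$. It depends smoothly on $s$ by the implicit function theorem, since $T$ is smooth on $U$.

We extend $v(s)$ homogeneously to $\mathbb R^{n+1}\setminus\{0\}$, which preserves (16). From now on all functions are evaluated at $(v(s),s)$. With $P:=2v-\Sigma$, Lemma 2.2 yields
$$(dP,dP)+\sum_{i=0}^n(d\alpha_i^2+d\beta_i^2)=(ds,ds). \tag{17}$$
On $S^n$ we have $P=\bar s+O(\varepsilon)$ and $\alpha_i,\beta_i=O(\varepsilon)$.

*Sharing the normal directions.* Let $s\in S^n\cap\operatorname{supp}R_i$. By (a), $|s_i|\le Lw=O(\varepsilon)$. Hence $v_i=O(\varepsilon)$ and $x_{i+1}(v)-x_i(v)=O(\varepsilon)$. By the choice of $\theta_i$, it follows that
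$$\begin{aligned}
&x_{i+1}(v)\le b_i+O(\varepsilon)&&\text{on }S^n\cap\operatorname{supp}\alpha_i,\\
&x_i(v)\ge a_i\ \text{ and }\ s_i=O(\varepsilon)&&\text{on }S^n\cap\operatorname{supp}\beta_i .
\end{aligned}\tag{18}$$
Let $\varepsilon$ be small. Since $x_0=0<a_0$ and $x_{n+1}=1>b_n$, we get $\beta_0\equiv0$ and $\alpha_n\equiv0$. Since $b_{m-1}<a_m$, the functions $\alpha_{m-1}$ and $\beta_m$ have disjoint supports. We set
$$z_m:=\alpha_{m-1}+\beta_m,\qquad1\le m\le n.$$
By (1) and (17), the map $(P,z)$ is a homogeneous isometric immersion.

Property (i) holds for small $\varepsilon$. By (18), as $\varepsilon\to0$, every accumulation point of points $P(s)$ with $s\in S^n\cap\operatorname{supp}z_m$ lies in $D_m$. By compactness, (ii) also holds for small $\varepsilon$. ∎

For small $\eta$ the image of $S^n$ lies in an open hemisphere of $S^{2n}$, so these immersions are not totally geodesic.

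### 4.2. Immersions with small image

Away from $D_m$ the $m$-th normal direction is still free. We use it to shrink the simplex, one dimension at a time. For $v\in\Delta$ let
$$p_m(v):=\Big(0,\dots,0,\sqrt{v_0^2+\dots+v_m^2},\ v_{m+1},\dots,v_n\Big)\in\Delta .$$
Then $p_0$ is the identity and $p_n$ is constant.

**Lemma 4.2.** *Let $0\le m\le n$ and $0<\kappa<1$. There are numbers $0<b_0<a_1<b_1<\dots<b_{m-1}<a_m<\kappa$, an open cone $N\supset\Delta$, and a homogeneous isometric immersion*
$$(Q,\zeta_1,\dots,\zeta_m):N\to\mathbb R^{n+1}\times\mathbb R^m$$
*such that $|(Q,\zeta)-(p_m,0)|<\kappa$ on $\Delta$ and each $\zeta_j$ vanishes on a neighbourhood of $D_j$.*

*Proof.* For $m=0$ there are no numbers to choose, and we take the identity. Let $m\ge1$ and assume the statement for $m-1$ and all values of $\kappa$. Fix $a_m\in(0,\kappa)$.

Choose a smooth unit speed curve $k:[0,\pi]\to S^2$ such that

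- $|k-(0,1,0)|<\kappa/2$ on $[0,\pi/2]$;
- the third component of $k$ vanishes on $[\pi/2,\pi]$ and on $[0,\varphi_0]$ for some $\varphi_0>0$.

Such a curve starts along the equator, winds around in a small disc, and then leaves along the equator. The cone $h(\varrho\cos\varphi,\varrho\sin\varphi):=\varrho\,k(\varphi)$ is continuous on the closed upper half-plane and is an isometric immersion of the open one.

Let $J$ be a skew-symmetric matrix with
$$(Ju)_{m-1}=-\sum_{j\ge m}u_j,\qquad(Ju)_m=u_{m-1}+\sum_{j>m}u_j .$$
For $t\geq0$ write $u':=e^{tJ}u$, and define
$$\Phi_t(u):=(u'_0,\dots,u'_{m-2},\,h_1,\,h_2,\,u'_{m+1},\dots,u'_n;\ h_3),\qquad h=h(u'_{m-1},u'_m).$$
This is a homogeneous isometric immersion of $\{u'_m>0\}$ into $\mathbb R^{n+1}\times\mathbb R$.

Now let $u=p_{m-1}(v)$ with $v\in\Delta$. Its coordinates are nonnegative, those of index below $m-1$ vanish, and their sum is at least $1$. For small $t>0$ we obtain, uniformly in $v$:

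1. We have $u'_m\ge t-O(t^2)>0$.
2. If $x_m(v)=0$, then $u_{m-1}=0$, and so $u'_{m-1}\le-t+O(t^2)<0$.
3. If $v_m=0$ and $x_m(v)\ge a_m$, then $u_m=0$ and $u_{m-1}$ is bounded away from zero. So the polar angle of $(u'_{m-1},u'_m)$ lies in $(0,\varphi_0)$.
4. We have $|\Phi_t(u)-(p_m(v),0)|<\kappa$, because for $t=0$ the left-hand side is at most $\kappa/2$.

Fix such a $t$. By 2 and compactness, there is $b_{m-1}\in(0,a_m)$ such that $u'_{m-1}<0$ whenever $x_m(v)\le b_{m-1}$. Together with 1 and 3, this shows that the last component of $\Phi_t$ vanishes on a neighbourhood of the compact set $p_{m-1}(D_m)$.

Let $(Q',\zeta_1,\dots,\zeta_{m-1})$ be given by the induction hypothesis for some $\kappa'<b_{m-1}$, and define $(Q,\zeta_m):=\Phi_t\circ Q'$. If $\kappa'$ is small enough, then by 1 this map is defined on an open cone containing $\Delta$, and $\zeta_m$ vanishes near $D_m$. The map $(Q,\zeta_1,\dots,\zeta_m)$ is a homogeneous isometric immersion, and the required estimate follows from 4. ∎

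Combining the two constructions gives the main result.

**Theorem 4.3.** *For every $n\ge2$ and every $\kappa>0$ there is a smooth isometric immersion of the unit sphere $S^n$ into the unit sphere $S^{2n}$ whose image lies within Euclidean distance $\kappa$ of a point of $S^{2n}$.*

*Proof.* We may assume $\kappa<1$. Take $(Q,\zeta)$ from Lemma 4.2 with $m=n$, and complete the numbers obtained there to a sequence (15) by choosing $a_0\in(0,b_0)$ and $b_n\in(a_n,1)$. Let $(P,z)$ be given by Proposition 4.1.

For small $\eta$, property (i) shows that $P$ takes values in $N$. Property (ii) shows that $\zeta_m\circ P$ and $z_m$ have disjoint supports. Hence
$$F:=\big(Q\circ P,\ \ \zeta_1\circ P+z_1,\ \dots,\ \zeta_n\circ P+z_n\big)$$
is a smooth homogeneous map into $\mathbb R^{2n+1}$, and by (1),
$$(dF,dF)=(dP,dP)+\sum_{m=1}^ndz_m^2=(ds,ds).$$
By Section 2.1, $F$ restricts to an isometric immersion $S^n\to S^{2n}$.

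As $\eta\to0$, the values $F(s)$ converge to $(Q,\zeta)(\bar s)$, uniformly on $S^n$. So for small $\eta$ they lie within distance $\kappa$ of the point $(p_n,0)$. ∎

Ferus' theorem [4] states that every smooth isometric immersion $S^n\to S^{n+p}$ with $p\le n-1$ is totally geodesic. Since a totally geodesic sphere contains antipodal points, we obtain the exact threshold:

**Corollary 4.4.** *Let $n\ge2$. A smooth isometric immersion $S^n\to S^{n+p}$ that is not totally geodesic exists if and only if $p\ge n$.*

**Remark 4.5.** Jerrard and Pakzad [6] proved that a $W^{2,p}$ isometric immersion of a flat $d$-dimensional domain into $\mathbb R^{d+k}$, $1\le k<d$, is of class $C^1$ if $p\ge\min\{2k,d\}$. For $d=n+1$, the cone $F$ above, extended by $F(0)=0$, lies in $W^{2,p}_{\mathrm{loc}}(\mathbb R^d,\mathbb R^{2d-1})$ for all $p<d$. It is homogeneous and not linear, hence not differentiable at the origin. So their exponent cannot be lowered when $k=d-1$.
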